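\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Ret}{\mathcal{R}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\supp}{\operatorname{supp}}

\title[Sparse horocycle orbits beyond lattices]{Sparse horocycle orbits in quotients of $PSL_2(\mathbb{R})$ by finitely generated groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Streck proved that for a lattice $\Gamma\subset PSL_2(\R)$, every non-periodic horocycle orbit equidistributes along the times $n^{1+\gamma}$ if $\gamma$ is small. We remove the assumption of finite volume. For every finitely generated non-elementary Fuchsian group, every non-closed horocycle sampled at the times $\pm n^{1+\gamma}$ equidistributes with respect to the Burger--Roblin measure, provided that $0<\gamma<c$. The constant $c>0$ depends only on the dimension $\delta$ of the limit set. For $\delta>\frac12$ one can take $c=\delta(2\delta-1)/(3+3\delta-2\delta^2)$, which is $\frac14$ for lattices. In infinite volume the statement fails for $\gamma>\delta/(1-\delta)$.
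\end{abstract}
\maketitle

\section{Introduction}
Let $G:=PSL_2(\R)$, let $\Gamma\subset G$ be a finitely generated, non-elementary discrete subgroup, and let $X:=\Gamma\backslash G$. We write $\Lambda\subset\R\cup\{\infty\}$ for the limit set of $\Gamma$ and $\delta\in(0,1]$ for its Hausdorff dimension. One has $\delta=1$ precisely when $\Gamma$ is a lattice. Put
\[
h(t):=\begin{pmatrix}1&t\\0&1\end{pmatrix},\quad
a(y):=\begin{pmatrix}y^{\frac12}&0\\0&y^{-\frac12}\end{pmatrix},\quad
\bar h(w):=\begin{pmatrix}1&0\\w&1\end{pmatrix}.
\]
Right multiplication by $h(t)$ is the \textit{horocycle flow} on $X$, and right multiplication by $a(e^t)$ is the \textit{geodesic flow}. All recurrence of the horocycle flow takes place in
\[
\E:=\{\Gamma g: g\cdot\infty\in\Lambda\},
\]
which is all of $X$ for a lattice. The horocycles that are not closed in $X$ are exactly the orbits of the non-periodic points of $\E$. For lattices, these equidistribute with respect to the Haar measure by a theorem of Dani and Smillie \cite{DS}. In general the Haar measure is replaced by the \textit{Burger--Roblin measure} $m$, an invariant Radon measure with support $\E$ which is infinite unless $\Gamma$ is a lattice \cite{Burger}, \cite{Roblin}. Equidistribution with respect to $m$ is due to Schapira \cite{Schapira}; see Edwards \cite{Edwards} for effective results.

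A conjecture of Shah \cite{Shah} predicts that for lattices, equidistribution survives sampling at the times $n^{1+\gamma}$, for every $\gamma>0$ and every non-periodic point. For co-compact $\Gamma$, Venkatesh proved this for $\gamma$ below a constant depending on the spectral gap \cite{Venkatesh}. His range was enlarged to $\gamma<\frac1{26}$ by Tanis and Vishe \cite{TV} and to $\gamma<\frac1{13}$ by Flaminio, Forni and Tanis \cite{FFT}. For lattices with cusps, Zheng treated Diophantine points \cite{Zheng}. Streck then treated all non-periodic points, for $\gamma$ below a constant $c(\Gamma)<\frac1{3600}$ \cite{Streck}. For such lattices, Kanigowski and Radziwi\l\l{} proved that the sampled orbits are dense when $\gamma<1$ \cite{KR}.

In this paper we extend the equidistribution theorem of \cite{Streck} from lattices to all finitely generated non-elementary groups, still with no Diophantine condition on the point. We are not aware of an earlier result of this kind in infinite volume. There a horocycle of length $T$ may spend only time $T^\delta$ in a given compact set, and all errors have to be small compared to this.

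We need some notation. For $p=\Gamma g$, let $\dist(p)$ be the hyperbolic distance from $g\cdot i$ to $\Gamma\cdot i$. As in \cite{Streck}, we set
\[
r(p,T):=T\exp(-\dist(pa(T))).
\]
Reading the Patterson--Sullivan density in the coordinate $t\mapsto g\cdot t$ gives atomless Radon measures $\mu_g$ on $\R$ with support $\R\cap g^{-1}\Lambda$. They depend only on $p=\Gamma g$, so we also write $\mu_p$, and they satisfy
\begin{equation}\label{eq:conf}
d\mu_g(b\cdot t)=|b'(t)|^\delta\,d\mu_{gb}(t)\qquad(b\in G).
\end{equation}
For a lattice, $\mu_p$ is Lebesgue measure. We write $e(x):=e^{2\pi ix}$, and $F\asymp F'$ means $F\ll F'\ll F$. Implied constants may depend on $\Gamma$, $\gamma$, the point $p$, the test function $f$ and any fixed compact sets.

\begin{theorem}\label{main}
There is a constant $c=c(\delta)>0$, which for $\delta>\frac12$ can be taken to be
\[
c=\frac{\delta(2\delta-1)}{3+3\delta-2\delta^2},
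\]
such that for every $0<\gamma<c$ there is an $\eta>0$ with the following properties. Let $p\in\E$ and write $r=r(p,N^{1+\gamma})$.
\begin{enumerate}
\item For every $f\in C_c^\infty(X)$ and either choice of sign,
\[
\left|\sum_{n\le N}f\big(ph(\pm n^{1+\gamma})\big)-\int_0^Nf\big(ph(\pm u^{1+\gamma})\big)\,du\right|\ll N^{1-\eta}r^{\delta-1}.
\]
\item If $p$ is not periodic, then for every $f\in C_c(X)$,
\[
\frac1{Z(N)}\sum_{n\le N}\Big(f\big(ph(n^{1+\gamma})\big)+f\big(ph(-n^{1+\gamma})\big)\Big)\longrightarrow\int f\,dm,
\]
where, for large $N$,
\[
Z(N):=\frac1{1+\gamma}\int_{1\le|t|\le N^{1+\gamma}}|t|^{-\frac\gamma{1+\gamma}}\,d\mu_p(t)\asymp Nr^{\delta-1}.
\]
\end{enumerate}
\end{theorem}

For a lattice, the error in (1) is $N^{1-\eta}$. By \cite{DS}, the one-sided sequence $ph(n^{1+\gamma})$ then equidistributes for every non-periodic $p$ and every $0<\gamma<\frac14$. In infinite volume both signs are needed in (2), because one half of a non-closed horocycle can escape through a funnel.

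Some restriction on $\gamma$ is necessary in infinite volume, and $c(\delta)$ must tend to zero with $\delta$.

\begin{prop}\label{obstruction}
If $\delta<1$ and $\gamma>\frac\delta{1-\delta}$, there are non-periodic points $p\in\E$ for which both sequences $ph(\pm n^{1+\gamma})$ leave every compact set.
\end{prop}

The natural extension of Shah's conjecture is that (2) holds for all $0<\gamma<\frac\delta{1-\delta}$. Theorem \ref{main} falls short of this range.

Apart from classical Patterson--Sullivan theory, we use two results. The first handles continuous time and fixes our normalisation of $m$.

\begin{theorem}[Schapira \cite{Schapira}; see also \cite{MS}]\label{schapira}
For every non-periodic $p\in\E$ and every $f\in C_c(X)$,
\[
\lim_{T\to\infty}\frac1{\mu_p([-T,T])}\int_{-T}^Tf(ph(t))\,dt=\int f\,dm.
\]
\end{theorem}

The second is needed only when $\delta\le\frac12$.

\begin{theorem}[Bourgain--Dyatlov \cite{BD}, Theorem 2]\label{bd}
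Suppose that $\Gamma$ has no cusps, $\delta<1$ and $\Lambda\subset\R$, and let $\mu$ be the Patterson--Sullivan measure. There is an $\eps_1>0$, depending only on $\delta$, such that
\[
\int\A(x)e(\xi\varphi(x))\,d\mu(x)\ll_C|\xi|^{-\eps_1}\qquad(|\xi|>1)
\]
whenever $\varphi$ is real, $\|\varphi\|_{C^2}+\|\A\|_{C^1}\le C$ and $|\varphi'|\ge C^{-1}$ on $\Lambda$.
\end{theorem}

Torsion plays no role in these statements, as one can pass to a subgroup of finite index. We may assume that $\eps_1\le\delta/4$.

The proofs in \cite{Venkatesh} and \cite{Streck} approximate $n^{1+\gamma}$ by arithmetic progressions. We instead thicken the difference between the sampled orbit and the continuous orbit to a function on $X$, and estimate its $L^2$ norm. Unfolding gives oscillatory integrals indexed by the elements of $\Gamma$. Because $t^{1+\gamma}$ is convex, the phases are non-degenerate for every element other than the identity (Claim \ref{claim:phase}). This includes the parabolic elements responsible for nearly closed horocycles.

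Close returns of horocycles were used to bound twisted integrals in \cite{FFT}. Second moment arguments for fractal measures of dimension above $\frac12$ go back to Kaufman \cite{Kaufman} and to Queff\'elec and Ramar\'e \cite{QR}.

\section{On the geometry measured by the parameter $r$}\label{sec2}
We recall some standard facts; see \cite{Beardon}, \cite{Sullivan}, \cite{SV}, \cite{Roblin}. First,
\begin{equation}\label{eq:orbit}
\#\{\sigma\in\Gamma: d(i,\sigma i)\le R\}\ll e^{\delta R}.
\end{equation}
The traces of the elliptic and hyperbolic elements of $\Gamma$ are bounded away from $\pm2$. If $\Gamma$ has a cusp, then $\delta>\frac12$.

The cusps lift to a $\Gamma$-invariant family of disjoint horoballs, which we choose not to contain $i$. Each has an infinite cyclic stabiliser, and its boundary stays within distance $O(1)$ of $\Gamma i$. If $z$ is at bounded distance from the convex hull of $\Lambda$, then either $d(z,\Gamma i)\ll1$, or $z$ lies in one of the horoballs at depth $d(z,\Gamma i)+O(1)$.

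Finally, the shadow lemma (\cite{Sullivan}, \cite{SV}; see \cite{MS} for this form) states that if $g\cdot\infty$ and $g\cdot0$ both lie in $\Lambda$, then for $q=\Gamma g$ and all $L>0$,
\begin{equation}\label{eq:shadow}
\mu_q([-L,L])\asymp L\,r(q,L)^{\delta-1}\ge L^\delta,
\end{equation}
with constants depending only on $\Gamma$. A point in a compact subset of $\E$ is moved into this position by the horocycle flow in bounded time. Hence \eqref{eq:shadow} also holds uniformly on compact subsets of $\E$, for $L$ large. The shadow lemma also shows that an arc of length $x$ centred on $\Lambda$ has Patterson--Sullivan measure $\gg x^\delta$. Therefore
\begin{equation}\label{eq:box}
\text{the $x$-neighbourhood of $\Lambda$ in the circle has measure}\ll x^{1-\delta}.
\end{equation}

For the rest of this section, fix $p=\Gamma g\in\E$ and let $T$ be large. For $1\le\lambda\le T$ we put
\[
r:=r(p,T),\quad r_\lambda:=\min(r,\lambda),\quad Y:=T/r,\quad g_T:=ga(T),\quad z:=g_T\cdot i.
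\]
Then $1\ll r\le T$, and $z$ is at bounded distance from the convex hull of $\Lambda$. So either $Y\ll1$, or $z$ lies at depth $\log Y+O(1)$ in one of the horoballs, which we call $H$. Without cusps, $r\asymp T$.

\begin{lemma}\label{returns}
Let $K\subset X$ be compact and let $\Ret:=\{t:|t|\le2T,\ ph(t)\in K\}$. The $\lambda$-neighbourhood of $\Ret$ has measure $\ll T(r_\lambda/r)^{1-\delta}$. In particular, $|\Ret|\ll Tr^{\delta-1}$.
\end{lemma}
\begin{proof}
The bound $O(T)$ is trivial, and we may assume that $\lambda$ exceeds a large constant. By \eqref{eq:shadow}, $\mu_p([t-\lambda,t+\lambda])\gg\lambda^\delta$ for $t\in\Ret$, while $\mu_p([-3T,3T])\ll Tr^{\delta-1}$. Hence a maximal $2\lambda$-separated subset of $\Ret$ has $O(Tr^{\delta-1}\lambda^{-\delta})$ elements.
\end{proof}

\begin{lemma}\label{directions}
Let $\tilde K\subset G$ be compact. Let $S$ be the set of points $\sigma g\cdot\infty$, where $\sigma\in\Gamma$ is such that $\sigma gh(t)\in\tilde K$ for some $|t|\le2T$. If $\lambda^{2-\delta}\le T$, the $O(\lambda^{-1})$-neighbourhood of $S$ in the circle has measure $\ll r_\lambda^\delta\lambda^{-1}\log T$.
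\end{lemma}
\begin{proof}
Since $S\subset\Lambda$, this follows from \eqref{eq:box} if $r\gg\lambda$. We may therefore assume that $r<\lambda$ and $z\in H$.

Take $\sigma$ and $t$ as in the statement. The point $z$ is within $O(1)$ of $gh(t)a(T)\cdot i$. So the geodesic ray from $i$ to $\sigma g\cdot\infty$ passes within $O(1)$ of $\sigma z$ at time $\log T$. At that time it has depth $\log Y+O(1)$ in $\sigma H$. Writing $j:=\lfloor d(i,\sigma H)\rfloor$, it follows that $j\le\log r+O(1)$, and that $\sigma g\cdot\infty$ is within $O(e^{-j}Y^{-1})$ of the base point of $\sigma H$.

The point of a horoball closest to $i$ is within $O(1)$ of $\Gamma i$. By \eqref{eq:orbit}, there are thus $O(e^{\delta j})$ horoballs with a given $j$. The measure in question is
\[
\ll\sum_{0\le j\le\log r+O(1)}e^{\delta j}\Big(\frac1\lambda+\frac{e^{-j}}Y\Big)\ll\frac{r^\delta}\lambda+\frac rT\log T,
\]
and $r/T\le r^\delta\lambda^{1-\delta}/T\le r^\delta/\lambda$.
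\end{proof}

For $\sigma\in\Gamma$, let $\eps(\sigma):=\min_\pm\|g_T^{-1}\sigma g_T\pm\mathrm{Id}\|$, using the Euclidean norm on matrices.

\begin{lemma}\label{count}
For all $E>0$,
\[
\#\{\sigma\ne1:\eps(\sigma)\le E\}\ll YE+Y^{2-2\delta}E^{2\delta}.
\]
The term $YE$ can be omitted if there are no cusps. Moreover, $\eps(\sigma)\gg Y^{-1}$ for $\sigma\neq1$.
\end{lemma}
\begin{proof}
If $\eps(\sigma)\le E$, then $d(z,\sigma z)\le2\log(2+E)$. Suppose first that $Y\ll1$. Then $\Gamma g_T$ lies in a fixed compact set, so $\eps(\sigma)\gg1$, and \eqref{eq:orbit} gives the bound $O(E^{2\delta})$.

Now let $z\in H$, and let $\pi$ generate the stabiliser of $H$. We have $\eps(\pi^j)\asymp|j|/Y$, so the powers of $\pi$ contribute $O(YE)$. Let $o$ be the point of $\partial H$ closest to $z$. Then
\[
d(z,\pi^jo)=\log Y+2\log(1+|j|/Y)+O(1).
\]
If $\sigma H\ne H$, then $\eps(\sigma)\gg1$. The geodesic from $z$ to $\sigma z$ leaves $H$ within $O(1)$ of some $\pi^jo$, and later enters $\sigma H$ within $O(1)$ of some $\sigma\pi^lo$. Hence
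\[
\exp d(o,\pi^{-j}\sigma\pi^lo)\ll E^2Y^{-2}(1+|j|/Y)^{-2}(1+|l|/Y)^{-2}.
\]
We apply \eqref{eq:orbit} for each $(j,l)$. The sum over $j$ and $l$ converges because $\delta>\frac12$, and gives $O(E^{2\delta}Y^{2-2\delta})$.
\end{proof}

We also need Theorem \ref{bd} at all scales.

\begin{lemma}\label{decay}
Let $\delta\le\frac12$, let $q\in\E$ and let $\xi>0$. Let $\A\in C^1$ be supported in an interval $J$ of length $\ell$, with $|\A|\ll1$ and $|\A'|\ll\ell^{-1}$. Let $\theta$ be real, with $|\theta'|\asymp\xi/\ell$ and $|\theta''|\ll\xi/\ell^2$ on $J$. Then, uniformly in $q$,
\[
\int\A(t)e(\theta(t))\,d\mu_q(t)\ll\ell^\delta\xi^{-\eps_1}.
\]
\end{lemma}
\begin{proof}
Conjugate $\Gamma$ so that $\Lambda\subset\R$. We may assume that $J$ contains a point $t_0\in\supp\mu_q$. Both endpoints of the geodesic through $qh(t_0)a(\ell)$ lie in $\Lambda$. As there are no cusps, this point has a representative $g'$ in a fixed compact subset of $G$. By \eqref{eq:conf}, the integral equals
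\[
\ell^\delta e(\theta(t_0))\int\A(t_0+\ell x)\,e(\xi\varphi(x))\,d\mu_{g'}(x),\qquad\varphi(x):=\frac{\theta(t_0+\ell x)-\theta(t_0)}\xi.
\]
This is $O(\ell^\delta)$, which suffices for $\xi\le1$. On the interval of integration, $\varphi$ is bounded in $C^2$ and $|\varphi'|\asymp1$. We change variables by $g'$, multiply by a fixed cutoff equal to $1$ near $\Lambda$, and extend the phase off the support of the amplitude with the same bounds. Theorem \ref{bd} then applies with $C\ll1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{obstruction}]
Let $p$ lie on a closed geodesic. Then the points $pa(y)$ are non-periodic points of $\E$, and $r(p,T)\asymp T$. Let $K$ be compact. Since $pa(y)h(t)=ph(yt)a(y)$, Lemma \ref{returns} gives
\[
\big|\{y\in[1,2]:pa(y)h(\pm n^{1+\gamma})\in K\}\big|\ll n^{-(1+\gamma)(1-\delta)}.
\]
This is summable for $\gamma>\frac\delta{1-\delta}$. By the Borel--Cantelli lemma, applied to a countable exhaustion of $X$ by compact sets, $pa(y)$ has the required property for almost every $y\in[1,2]$.
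\end{proof}

\section{Proof of Theorem \ref{main}}
Write $\alpha:=1+\gamma$ and $\nu:=1/\alpha$. Set
\[
\kappa:=\begin{cases}\dfrac{\delta(2\delta-1)}{2\delta+3}&\text{if }\delta>\frac12,\\[2mm]\eps_1/4&\text{if }\delta\le\frac12,\end{cases}
\qquad\text{and}\qquad c:=\frac\kappa{1-\kappa}.
\]
The assumption $0<\gamma<c$ then reads $0<1-\nu<\kappa$. We fix a small $\eps_0=\eps_0(\Gamma)>0$, to be determined in Claim \ref{claim:phase}. The main step is the following estimate on a single scale.

\begin{prop}\label{onescale}
Let $p\in\E$ and $f\in C_c^\infty(X)$. Let $T$ be large, and put $N:=T^\nu$, $s:=T/N$ and $r:=r(p,T)$. For every interval $I\subset[T,(1+\eps_0)T]$, the quantity
\[
\Delta(I):=\sum_{n^\alpha\in I}f(ph(n^\alpha))-\int_{u^\alpha\in I}f(ph(u^\alpha))\,du
\]
satisfies $\Delta(I)\ll Nr^{\delta-1}(sT^{-\kappa})^{\frac12}\log^2T$.
\end{prop}

Here $s$ is the order of the spacing between sampling times, and $sT^{-\kappa}$ is a negative power of $T$.

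\begin{proof}[Proof of Theorem \ref{main} assuming Proposition \ref{onescale}]
Let $T=N^\alpha$. We claim that for some $\eta_0>0$ and all $1\le T'\le T$,
\begin{equation}\label{eq:growth}
T'^\nu r(p,T')^{\delta-1}\ll(T'/T)^{\eta_0}\,T^\nu r(p,T)^{\delta-1}.
\end{equation}
The triangle inequality gives $r(p,T')\ge(T'/T)^2r(p,T)$. For $\delta>\frac12$ we can therefore take $\eta_0=\nu-2(1-\delta)$, which is positive because $\kappa<2\delta-1$. For $\delta\le\frac12$ we have $r(p,T')\asymp T'$, and we take $\eta_0=\nu-(1-\delta)>0$. In particular, $Nr^{\delta-1}\gg T^{\eta_0}$.

Cover $[1,T]$ by intervals whose endpoints form a geometric progression with ratio $1+\eps_0$. Summing the bounds of Proposition \ref{onescale} with the help of \eqref{eq:growth} gives (1) for the positive sign. The negative sign follows by conjugating with $\mathrm{diag}(1,-1)$.

For (2), the estimate $Z(N)\asymp Nr^{\delta-1}$ follows from \eqref{eq:shadow} and \eqref{eq:growth}. In particular $Z(N)\to\infty$. The weight $|t|^{\nu-1}$ decreases with $|t|$, so Theorem \ref{schapira} and partial integration give
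\[
\sum_\pm\int_0^Nf(ph(\pm u^\alpha))\,du=\nu\int_{-T}^Tf(ph(t))|t|^{\nu-1}dt=\Big(\int f\,dm+o(1)\Big)Z(N).
\]
Together with (1), this proves (2) for smooth $f$. A real $f\in C_c(X)$ can be squeezed between functions in $C_c^\infty(X)$ with nearly the same integral, which gives the general case.
\end{proof}

\begin{proof}[Proof of Proposition \ref{onescale}]
We may assume that $f$ is real. Write $p=\Gamma g$ and use the notation of Section \ref{sec2}, with
\[
\lambda:=T^{\frac{4\delta}{2\delta+3}}\ \text{ if }\delta>\tfrac12,\qquad\lambda:=T^{\frac12}\ \text{ if }\delta\le\tfrac12.
\]
In both cases $s\le T^{\frac12}\le\lambda$. Also $\lambda^{2-\delta}\le T$, because $4\delta^2-6\delta+3>0$.

\medskip\noindent\textit{Thickening the orbit.}
Let $\rho_1$ be the product of $\max(x,0)^{11}/11!$ with a cutoff which is supported in $[-\eps_0,\eps_0]$ and equals $1$ near $0$. Then $\phi(0)=\int\phi^{(12)}\rho_1+\int\phi\rho_2$ for all smooth $\phi$, where $\rho_2$ is a fixed smooth function supported in the same interval. We apply this along $h$ and then along $a$. It shows that $f$ is a sum of four functions of the form
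\[
q\mapsto\iint f_0\big(qh(x)a(e^y)\big)\rho(x,y)\,dx\,dy,
\]
with $f_0\in C_c^\infty(X)$ and with $\rho\in C^{10}$ supported in $[-\eps_0,\eps_0]^2$. It suffices to treat one of them. Put
\[
b(t,y):=\sum_{n\ge1}\rho(t-n^\alpha,y)-\int_0^\infty\rho(t-u^\alpha,y)\,du.
\]
For $t\in I$, this is $O(1)$ if $t$ is within $1$ of a sampling time, and $O(s^{-1})$ otherwise. We have
\[
\Delta(I)=\int_I\int f_0\big(ph(t)a(e^y)\big)\,b(t,y)\,dy\,dt+O(1).
\]

Let $K$ be a compact set containing every $q$ with $qa(e^y)\bar h(w)\in\supp f_0$ for some $|y|,|w|\le1$, and let $\Ret$ be as in Lemma \ref{returns}. Put $\omega(t):=\max(0,1-\lambda^{-1}d(t,\Ret))$ if $\delta>\frac12$, and $\omega:=1$ if $\delta\le\frac12$. Fix a smooth $\chi\ge0$ supported in $[-1,1]$ with integral $1$.

In the coordinates $\zeta=gh(t)a(e^y)\bar h(w)$, which cover almost all of $G$, the Haar measure is $e^{-y}dt\,dy\,dw$. Define
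\[
V(\zeta):=1_I(t)\,\omega(t)\,e^yb(t,y)\,\lambda\chi(\lambda w),\qquad W(\Gamma\zeta):=\sum_{\sigma\in\Gamma}V(\sigma\zeta).
\]
Since $f_0$ is Lipschitz and $\omega=1$ on $\Ret$, unfolding gives
\[
\Delta(I)=\int_Xf_0W+O\big(1+\lambda^{-1}|\Ret|\big).
\]
By Lemma \ref{returns}, $\lambda^{-1}|\Ret|\ll Nr^{\delta-1}s/\lambda$. The bound we are aiming for is at least $T^{\delta-\kappa}\ge1$, so both error terms are acceptable.

If $\delta>\frac12$, put $\Phi:=1$. If $\delta\le\frac12$, put $\Phi(q):=\mu_q([-L_0,L_0])$, with $L_0$ so large that $\Phi\gg1$ on $\supp f_0$.

Lift $\supp f_0\cap\supp W$ to a fixed compact subset of $G$. Every point $\zeta$ of the lift has the form $\sigma gh(t)a(e^y)\bar h(w)$ with $|t|\le2T$, $|y|\le\eps_0$ and $|w|\le\lambda^{-1}$. So $\zeta\cdot\infty$ is within $O(\lambda^{-1})$ of $\sigma g\cdot\infty$. Lemma \ref{directions} therefore bounds the volume of $\supp f_0\cap\supp W$, and the Cauchy--Schwarz inequality gives
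\begin{equation}\label{eq:CS}
\Big|\int_Xf_0W\Big|^2\ll\frac{r_\lambda^\delta\log T}\lambda\int_XW^2\Phi\le\frac{r_\lambda^\delta\log T}\lambda\sum_{\sigma\in\Gamma}|Q_\sigma|,
\end{equation}
where $Q_\sigma:=\int_GV(\zeta)V(\sigma\zeta)\Phi(\Gamma\zeta)\,d\zeta$.

\medskip\noindent\textit{The terms with $\sigma\ne1$.}
Let $\sigma\neq1$ with $Q_\sigma\ne0$, and write
\[
M=\begin{pmatrix}A&B\\C&D\end{pmatrix}:=g_T^{-1}\sigma g_T,\qquad\tau:=t/T.
\]
Multiplying matrices shows that
\begin{equation}\label{eq:bruhat}
Mh(\tau)=h(M(\tau))\,a(M'(\tau))\,\bar h\Big(\frac C{C\tau+D}\Big).
\end{equation}
So if $\zeta$ has coordinates $(t,y,w)$, then $\sigma\zeta$ has coordinates
\[
t^*=TM(\tau),\qquad y^*=y+\log M'(\tau),\qquad w^*=w+\frac{e^yC}{T(C\tau+D)}.
\]
The integrand of $Q_\sigma$ thus vanishes unless $t$ lies in
\[
J_\sigma:=\{t\in I:t^*\in I,\ |\log M'(\tau)|\le2\eps_0\}.
\]
This is a union of at most two intervals of length $\ll T/(1+|C|)$. The conditions $|w|,|w^*|\le\lambda^{-1}$ force $|C|\ll T/\lambda$.

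On $J_\sigma$, the numbers $\tau$, $M(\tau)$ and $M'(\tau)$ are all $1+O(\eps_0)$. Hence \eqref{eq:bruhat} gives, with an absolute implied constant,
\begin{equation}\label{eq:epsC}
|C|\le\eps(\sigma)\ll\eps_0+|C|.
\end{equation}
In particular, $\eps(\sigma)\ll T/\lambda$.

In the variable $u=t^\nu$, the sampling times are the integers, and the map $t\mapsto t^*$ becomes $F_\sigma(u):=(TM(u^\alpha/T))^\nu$. All cancellation comes from the next claim, which we prove at the end.

\begin{claim}\label{claim:phase}
If $\eps_0$ is small enough, then $|F_\sigma''(u)|\asymp\eps(\sigma)/N$ whenever $\sigma\ne1$ and $u^\alpha\in J_\sigma$.
\end{claim}

By Poisson summation, $b(t,y)=\sum_{k\ne0}b_k(t,y)e(kt^\nu)$ for $t\in I$, where
\[
b_k(t,y):=\int\rho\big(t-(t^\nu+v)^\alpha,y\big)\,e(kv)\,dv.
\]
Here $|v|\ll s^{-1}$ on the support, and each $v$-derivative of the first factor costs $O(s)$. The $t$-derivative of $t-(t^\nu+v)^\alpha$ is $1-(1+vt^{-\nu})^\gamma\ll T^{-1}$. Integrating by parts three times, we get
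\[
|b_k|+|\partial_yb_k|+T|\partial_tb_k|\ll\beta_k:=s^{-1}(1+|k|/s)^{-3}.
\]
Note that $\sum_{k\ne0}\beta_k|k|^{-x}\ll_x s^{-x}$ for $0\le x<1$.

We expand both factors $b$ in $Q_\sigma$ and fix $y$ and $w$. This gives
\begin{equation}\label{eq:Q}
Q_\sigma\ll\lambda\sum_{k,l\ne0}\beta_k\beta_l\,\sup_{y,w}\Big|\int_{J_\sigma}\A(t)\,e(\Theta(t^\nu))\,\Phi(\Gamma\zeta)\,dt\Big|,
\end{equation}
where $|y|\le\eps_0$, $|w|\le\lambda^{-1}$, $\Theta(u):=ku+lF_\sigma(u)$, and
\[
\A(t):=\omega(t)\,\omega(t^*)\,e^{y^*}\,\frac{b_k(t,y)}{\beta_k}\,\frac{b_l(t^*,y^*)}{\beta_l}\,\chi(\lambda w^*).
\]
We have $|\A|\ll1$. The $t$-derivatives of $y^*$ and of $\lambda w^*$ are $O(|C|/T)$. Hence $|\A'|\ll\lambda^{-1}$ if $\delta>\frac12$, and $|\A'|\ll(1+|C|)/T$ if $\delta\le\frac12$. By Claim \ref{claim:phase},
\[
|\Theta''|\asymp\varrho:=|l|\,\eps(\sigma)/N.
\]
On each component of $J_\sigma$, let $u_0$ be the value of $u$ at which $|\Theta'|$ is smallest. Then
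\begin{equation}\label{eq:stat}
|\Theta'(u)|\gg\varrho\,|u-u_0|.
\end{equation}

\medskip\noindent\textit{The case $\delta>\frac12$.}
In \eqref{eq:Q} we substitute $t=u^\alpha$, so that $dt\asymp s\,du$. We bound the range $|u-u_0|\le\varrho^{-\frac12}$ trivially. Elsewhere we integrate by parts once, using \eqref{eq:stat} and the monotonicity of $\Theta'$. The integral is
\[
\ll s\Big(\varrho^{-\frac12}+\frac s{\lambda\varrho}\log(T|l|)\Big).
\]
Summing over $k$ and $l$, and using $sN=T$ and $\lambda\ge T^{\frac12}$, we find
\[
Q_\sigma\ll\lambda\Big(\frac{T^{\frac12}}{\eps(\sigma)^{\frac12}}+\frac{T\log^2T}{\lambda\,\eps(\sigma)}\Big)\ll\lambda T^{\frac12}\big(\eps(\sigma)^{-\frac12}+\eps(\sigma)^{-1}\big)\log^2T.
\]
For $E\ll T/\lambda$ we have $E/Y\ll r/r_\lambda$, so the bound in Lemma \ref{count} is $O(YE(r/r_\lambda)^{2\delta-1})$. Summing dyadically over $Y^{-1}\ll\eps(\sigma)\ll T/\lambda$ gives
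\[
\sum_{\sigma\ne1}|Q_\sigma|\ll\lambda^{\frac12}\,\frac{T^2}r\Big(\frac r{r_\lambda}\Big)^{2\delta-1}\log^3T.
\]

It remains to bound $Q_1$. The support of $\omega$ is a union of intervals of length at least $\lambda\ge s$. On an interval of length $\lambda$, the integral of $b^2$ over $t\in I$ is $O(\lambda/s)$. So Lemma \ref{returns} gives $Q_1\ll\lambda N(r_\lambda/r)^{1-\delta}$.

We insert both estimates into \eqref{eq:CS} and use $r_\lambda\le\lambda$ and $r\le T$:
\begin{align*}
\frac{\big|\int_Xf_0W\big|^2}{(Nr^{\delta-1})^2}&\ll\Big(\frac{r_\lambda r^{1-\delta}}N+s^2\lambda^{-\frac12}r_\lambda^{1-\delta}\Big)\log^4T\\
&\le\big(s\lambda T^{-\delta}+s^2\lambda^{\frac12-\delta}\big)\log^4T=\big(sT^{-\kappa}+s^2T^{-2\kappa}\big)\log^4T.
\end{align*}
Since $s\le T^\kappa$, this is the required bound.

\medskip\noindent\textit{The case $\delta\le\frac12$.}
Now there are no cusps, so $r\asymp T$ and $\eps(\sigma)\asymp1+|C|$. Put $L:=T/\eps(\sigma)$. By \eqref{eq:conf},
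\[
\Phi(\Gamma\zeta)=\int\chi_{y,w}(v-t)\,d\mu_p(v),
\]
where the functions $\chi_{y,w}$ are uniformly bounded and have uniformly bounded support. By Fubini's theorem, the integral in \eqref{eq:Q} equals
\[
\int\chi_{y,w}(x)\int_{J_\sigma}\A(t)\,e(\Theta(t^\nu))\,d\mu_{ph(x)}(t)\,dx.
\]

From each component of $J_\sigma$ remove its endpoints and the point $u_0^\alpha$. On the rest, take a smooth dyadic partition of unity. It has $O(1)$ pieces of each dyadic length $\ell\ll L$, and each lies at distance $\asymp\ell$ from the removed points.

On such a piece, $|\Theta'|\gg\varrho\ell/s$ by \eqref{eq:stat}, and $\Theta'$ varies by $O(\varrho\ell/s)$. So $\theta(t):=\Theta(t^\nu)$ satisfies $|\theta'|\asymp\xi/\ell$ for some $\xi\gg\varrho\ell^2/s^2$. Moreover,
\[
|\theta''|\ll\varrho s^{-2}+|\theta'|T^{-1}\ll\xi/\ell^2.
\]
Lemma \ref{decay} therefore applies to each piece. As $\eps_1\le\delta/4$, the inner integral is
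\[
\ll\sum_{\ell\ll L}\ell^\delta(\varrho\ell^2/s^2)^{-\eps_1}\ll L^\delta(\varrho L^2/s^2)^{-\eps_1}=L^\delta(|l|L/s)^{-\eps_1}.
\]
Summing over $k$ and $l$ gives $Q_\sigma\ll\lambda(T/\eps(\sigma))^{\delta-\eps_1}$. By Lemma \ref{count},
\[
\sum_{\sigma\ne1}|Q_\sigma|\ll T^{2\delta}\lambda^{1-\delta-\eps_1}.
\]
Also $Q_1\ll\lambda\,\mu_p([-2T,2T])\ll\lambda T^\delta$. Hence \eqref{eq:CS} yields
\[
\Big|\int_Xf_0W\Big|^2\ll\big(\lambda^\delta T^\delta+T^{2\delta}\lambda^{-\eps_1}\big)\log T\ll T^{2\delta-2\kappa}\log T.
\]
Since $T^{\delta-\kappa}\asymp Nr^{\delta-1}\cdot sT^{-\kappa}$, the proposition follows in this case too, subject to Claim \ref{claim:phase}.
\end{proof}

\begin{proof}[Proof of Claim \ref{claim:phase}]
We have $F_\sigma'(u)=(M(\tau)/\tau)^{\nu-1}M'(\tau)\asymp1$ and $d\tau/du\asymp N^{-1}$. So we must show that
\[
\Xi(\tau):=\frac d{d\tau}\log F_\sigma'=(\nu-1)\Big(\frac{M'(\tau)}{M(\tau)}-\frac1\tau\Big)-\frac{2C}{C\tau+D}
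\]
satisfies $|\Xi|\asymp\eps(\sigma)$. On $J_\sigma$ the first term is $O(\eps_0)$ and $|C\tau+D|=1+O(\eps_0)$, with absolute constants. If $|C|\ge C_0\eps_0$ for a large absolute constant $C_0$, then $|\Xi|\asymp|C|\asymp\eps(\sigma)$ by \eqref{eq:epsC}.

Otherwise \eqref{eq:epsC} allows us to choose the sign of $M$ so that $M=\mathrm{Id}+O(\eps_0)$. If $\eps_0$ is small enough in terms of $\Gamma$, the trace of $M$ shows that $\sigma$ is parabolic. Thus $A+D=2$, and
\[
BC=AD-1=-(A-1)^2\le0.
\]
In particular, $\eps(\sigma)\asymp|B|+|C|$. Using $AD-BC=1$, one computes
\[
\tau(A\tau+B)(C\tau+D)\,\Xi(\tau)=-(1+\nu)AC\tau^2-2\nu BC\tau+(1-\nu)BD.
\]
The factor in front of $\Xi$ is $1+O(\eps_0)$. Since $\nu<1$ and $BC\le0$, the first and third terms on the right do not have opposite signs. The middle term is $O(\eps_0|C|)$ and is absorbed by the first. Hence $|\Xi|\asymp|B|+|C|$. This proves the claim, and with it Theorem \ref{main}.
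\end{proof}

\end{document}
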